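\documentclass[12pt]{amsart}

\usepackage{times,amsfonts,amsmath,amssymb,amsthm,eucal}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HD}{\operatorname{HD}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title[Dimensions of non-uniformly hyperbolic horseshoes]{Non-uniformly hyperbolic horseshoes and their stable sets have the expected Hausdorff dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the stable and unstable sets of the non-uniformly hyperbolic horseshoes of Palis and Yoccoz have Hausdorff dimensions $1+d_s$ and $1+d_u$, for every slightly thick initial horseshoe. This was conjectured by Palis and Yoccoz. In the same range, we prove that the horseshoes themselves have Hausdorff dimension $d_s+d_u$, as conjectured by Matheus, Palis and Yoccoz.
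\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s.intro}

This article is about the fractal geometry of the \emph{non-uniformly hyperbolic horseshoes} found by Palis and Yoccoz \cite{PY09} in heteroclinic bifurcations of surface diffeomorphisms. Our aim is to compute the Hausdorff dimensions of these sets and of their stable and unstable sets.

The results are Theorems \ref{t.A} and \ref{t.B} below. We first describe the setting and the earlier work.

\subsection{Heteroclinic bifurcations and slightly thick horseshoes}\label{ss.setting}

Let $K$ be a horseshoe of a $C^\infty$ diffeomorphism $g_0$ of a compact surface $M$, and let $p_s,p_u\in K$ be periodic points with different orbits. Assume that $W^s(p_s)$ and $W^u(p_u)$ have a quadratic tangency at a point $q\notin K$. Assume also that $K$ and the orbit $\mathcal{O}(q)$ have neighborhoods $U$ and $V$ whose union contains no full orbits other than those in $K\cup\mathcal{O}(q)$.

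Let $(g_t)_{|t|<t_0}$ be a smooth family unfolding the tangency with non-zero speed, so that two transverse intersections appear for $t>0$. The object of study is
$$\Lambda_{g_t}:=\bigcap_{n\in\mathbb{Z}}g_t^{-n}(U\cup V).$$

Write $d_s^0$ and $d_u^0$ for the transverse Hausdorff dimensions of $W^s(K)$ and $W^u(K)$. The horseshoe $K$ is \emph{slightly thick} if $d_s^0+d_u^0>1$ and
\begin{equation}\label{e.PY}
(d_s^0+d_u^0)^2+(\max\{d_s^0,d_u^0\})^2<(d_s^0+d_u^0)+\max\{d_s^0,d_u^0\}.
\end{equation}
For such horseshoes, Palis and Yoccoz construct a set of \emph{strongly regular parameters}, of density one at $t=0^+$, for which $\Lambda_{g_t}$ is a non-uniformly hyperbolic horseshoe. Its stable set consists of the preimages of a lamination, whose transverse dimension $d_s=d_s(g_t)$ is close to $d_s^0$, and the preimages of an \emph{exceptional set} $\cE^+$. The unstable set is described in the same way by a number $d_u$ and a set $\cE^-$.

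Palis and Yoccoz showed that $W^s(\Lambda_{g_t})$ has zero area. They conjectured \cite[p.~14]{PY09} that its Hausdorff dimension is close, and perhaps equal, to $1+d_s$. Two results in this direction are known. To state them, we write $\HD$ for Hausdorff dimension and we put
$$\beta^*:=\frac{(1-\min\{d_s^0,d_u^0\})(d_s^0+d_u^0)}{\max\{d_s^0,d_u^0\}\,(\max\{d_s^0,d_u^0\}+d_s^0+d_u^0-1)},$$
so that \eqref{e.PY} reads $\beta^*>1$.

\begin{theorem}[cf. \cite{MP} and \cite{MPY}]\label{t.known}
Let $K$ be slightly thick and let $t$ be strongly regular.
\begin{itemize}
\item[(a)] \emph{(Matheus--Palis)} One has $\HD(W^s(\Lambda_{g_t}))<2$.
\item[(b)] \emph{(Matheus--Palis--Yoccoz)} One has $\HD(W^s(\Lambda_{g_t}))=1+d_s$ if
\begin{equation}\label{e.MPY}
\frac53<\beta^*\leq 1+\min\left\{\frac{-\log|\lambda(p_s)|}{\log|\mu(p_s)|},\frac{\log|\mu(p_u)|}{-\log|\lambda(p_u)|}\right\},
\end{equation}
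where $\lambda(\cdot)$ and $\mu(\cdot)$ are the stable and unstable eigenvalues.
\end{itemize}
\end{theorem}

According to \cite{MPY}, the condition $\beta^*>5/3$ covers about $3\%$ of the slightly thick pairs $(d_s^0,d_u^0)$. When $d_s^0=d_u^0$, it asks for $\HD(K)<22/21$, whereas \eqref{e.PY} asks for $\HD(K)<6/5$.

It is also conjectured in \cite[Subsection 1.2]{MPY} that $\HD(\Lambda_{g_t})=d_s+d_u$. The bound obtained there, under \eqref{e.MPY}, is $\HD(\Lambda_{g_t})\leq 1+\min\{d_s,d_u\}$.

\subsection{Statement of the main results}

We prove both conjectures for all slightly thick horseshoes.

\begin{theorem}\label{t.A}
In the setting of Subsection \ref{ss.setting}, let $K$ be slightly thick. Then, for every strongly regular parameter $t$,
$$\HD(W^s(\Lambda_{g_t}))=1+d_s\quad\text{and}\quad\HD(W^u(\Lambda_{g_t}))=1+d_u.$$
Moreover, the exceptional sets satisfy $\HD(\cE^{\pm})<1+\min\{d_s,d_u\}$.
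\end{theorem}

\begin{theorem}\label{t.B}
Under the same assumptions,
$$\HD(\Lambda_{g_t})=d_s+d_u.$$
\end{theorem}

\begin{remark}
No new parameter exclusion is made. The definition of strong regularity in \cite{PY09} involves constants $\varepsilon_0\ll\eta\ll\tau\ll1$. As in \cite{PY09}, \cite{MP} and \cite{MPY}, each of them is understood to be sufficiently small in terms of the larger ones and of the family $(g_t)$.
\end{remark}

\subsection{Outline of the proofs of the main results}

Both theorems rest on one consequence of \eqref{e.PY}. Put $a=d_s^0+d_u^0$ and $b=\max\{d_s^0,d_u^0\}$. Then $(a+b)^2\leq2(a^2+b^2)<2(a+b)$, so $a+b<2$. Equivalently,
\begin{equation}\label{e.gap}
2(d_s^0+d_u^0-1)<\min\{d_s^0,d_u^0\}.
\end{equation}
Here $d_s^0+d_u^0-1$ is, roughly, the dimension of the critical locus, and the factor $2$ comes from the order of the tangency.

Theorem \ref{t.A} is a statement about $\cE^+$. The orbit of a point of $\cE^+$ alternates between affine-like maps $P_j\to Q_j$ and a folding map, and the widths of the strips $P_j,Q_j$ decay doubly exponentially. As in \cite{MP} and \cite{MPY}, we fix the first $k+1$ strips and pull back a thin part of $P_k$. A Jacobian computation, an idea already used in \cite{MPY}, shows that the resulting region has area at most about $\rho\approx|Q_k|^{1/2}$.

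The new point is that the \emph{boundary} of this region has almost bounded length, although the derivative of the pull-back is huge. We prove this with Yomdin's reparametrization argument \cite{Yo}, after extending the distortion estimates of \cite{PY09} to derivatives of high order. The region is then covered by about $1/\rho$ squares of side $\rho$. Summing over the strips gives
$$\HD(\cE^+)\leq1+2(d_s^0+d_u^0-1)+o(1),$$
which suffices by \eqref{e.gap}.

For Theorem \ref{t.B}, the difficulty pointed out in \cite{MPY} is that coverings of the stable and unstable sets need not be transverse. We avoid intersecting them. Instead, we grow an affine-like piece of orbit around each point of $\Lambda_{g_t}$, towards both the past and the future. The regularity of the parameter prevents this process from being blocked on both sides at once, and the charts that it produces are $1$-Lipschitz. The points that are blocked finitely often lie in countably many sets with a product structure. Those that are blocked infinitely often form a set of smaller dimension, by a Borel--Cantelli argument and \eqref{e.gap}.

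\subsection{Organization of the article}

Section \ref{s.prelim} states the results of \cite{PY09} that we use. Section \ref{s.derivatives} contains the estimates on derivatives of affine-like iterates. Theorems \ref{t.A} and \ref{t.B} are proved in Sections \ref{s.A} and \ref{s.B}, which are independent of each other.

\section{Preliminaries}\label{s.prelim}

The facts about non-uniformly hyperbolic horseshoes that we need are listed below as (F1)--(F9). All of them come from \cite{PY09}, and most are also reviewed in \cite{MP}. Each has a time-reversed version, in which vertical and horizontal strips, as well as $d_s$ and $d_u$, exchange roles. We use these versions freely.

\subsection{Strongly regular parameters}

We fix a strongly regular parameter $t\in[\varepsilon_0,2\varepsilon_0]$ and write $g=g_t$, $\Lambda=\Lambda_{g_t}$. Thus $\{t\}=\bigcap_mI_m$, where $(I_m)$ is a decreasing sequence of parameter intervals passing the strong regularity tests of \cite{PY09}. These tests involve an exponent $\beta>1$, chosen in terms of $g_0$.

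The letter $C$ denotes large constants depending only on the family $(g_t)$ and on $\beta$. Further dependence is shown by subscripts. We write $o(1)$ for quantities that can be made arbitrarily small by the choice of $\varepsilon_0\ll\eta\ll\tau\ll1$.

\subsection{Localization of the dynamics}

The continuation of $K$ has a Markov partition by finitely many disjoint rectangles $R_a$, with union $R$. Smooth charts identify $R_a$ with a product of intervals $I_a^s\times I_a^u$, with coordinates $(x,y)$. We measure distances in these charts with the maximum norm, and $\|\cdot\|_r$ denotes the $C^r$ norm.

The unfolding creates two \emph{parabolic tongues} $L_u,L_s\subset R$, each bounded by two smooth arcs, and a \emph{folding map} $G=g^{N_0}:L_u\to L_s$. The set $\Lambda$ is the maximal invariant set of
$$\widehat R:=R\cup\bigcup_{0<i<N_0}g^i(L_u).$$
The restrictions of $g$ to the strips $R_a\cap g^{-1}(R_{a'})$ of the Markov partition are the \emph{transition maps}. We denote by $W^s(\Lambda,\widehat R)$ the set of points whose forward orbit stays in $\widehat R$.

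\subsection{The class $\cR$ of affine-like iterates}

An \emph{affine-like iterate} $F=(P,Q,n)$ is a restriction $g^n:P\to Q$, from a vertical strip $P\subset R_a$ onto a horizontal strip $Q\subset R_{a'}$, that has an \emph{implicit representation} $(A,B)$. This means that $A$ and $B$ are smooth functions on $\Sigma_F:=I_a^u\times I_{a'}^s$, that
$$\phi_F(y,x):=(A(y,x),y)\quad\text{and}\quad\psi_F(y,x):=(x,B(y,x))$$
are diffeomorphisms from $\Sigma_F$ onto $P$ and $Q$, and that $F\circ\phi_F=\psi_F$. In particular,
\begin{equation}\label{e.jac}
(\det DF)\circ\phi_F=B_y/A_x.
\end{equation}
The \emph{length} of $F$ is $n$, and its \emph{widths} are $|P|:=\max|A_x|$ and $|Q|:=\max|B_y|$. Indices and primes carry over from $F$ to $P,Q,n,A,B$.

The \emph{simple composition} of $F_0$ and $F_1$ is the map $F_1\circ F_0$. When $G(Q_0\cap L_u)$ crosses $P_1$ far enough from its tip, the two branches of $F_1\circ G\circ F_0$ are the \emph{parabolic compositions} of $F_0$ and $F_1$. A transversality relation, defined in \cite[Section 5]{PY09}, decides which parabolic compositions are \emph{allowed}.

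Palis and Yoccoz attach to $t$ a countable class $\cR=\bigcup_m\cR(I_m)$ of affine-like iterates, with $g^j(P)\subset\widehat R$ for $0\leq j\leq n$. Its elements of length $0$ are the identity maps of the rectangles $R_a$. From now on, all strips called $P$ or $Q$ come from elements of $\cR$.

\medskip

\noindent\textbf{(F1)} \emph{Cone condition and distortion} (\cite[Subsection 5.3]{PY09}). There are constants $\lambda>1$ and $u_0,v_0>0$, with $u_0v_0>1$, such that the elements of positive length satisfy
$$\lambda|A_x|+u_0|A_y|\leq1,\qquad\lambda|B_y|+v_0|B_x|\leq1.$$
Moreover, $|A_x|\geq C^{-1}|P|$ and $|B_y|\geq C^{-1}|Q|$.

\medskip

After multiplying all vertical coordinates by the same constant, we may assume that $u_0=v_0>1$. With $\theta_0:=\max\{1/\lambda,1/u_0\}<1$, we then have
\begin{equation}\label{e.cone}
|A_x|+|A_y|\leq\theta_0,\qquad|B_x|+|B_y|\leq\theta_0\qquad(n\geq1).
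\end{equation}

\noindent\textbf{(F2)} \emph{Compositions} (\cite[Subsections 3.5 and 5.3]{PY09}). The elements of length $1$ are the transition maps, and $\cR$ is closed under simple composition. Every element of length $n>1$ is a simple or allowed parabolic composition of two elements of smaller positive lengths. If $F$ is an allowed parabolic composition of $F_0$ and $F_1$, then the quantity $\delta=\delta(Q_0,P_1)$, which measures the distance from $Q_0$ to the tip of $G^{-1}(P_1)$, satisfies
\begin{equation}\label{e.delta}
C^{-1}\left(|Q_0|^{1-\eta}+|P_1|^{1-\eta}\right)\leq\delta\leq C\varepsilon_0
\end{equation}
and
\begin{equation}\label{e.width}
|P|\leq C|P_0|\,|P_1|\,\delta^{-1/2}.
\end{equation}

\noindent\textbf{(F3)} \emph{Parents and children} (\cite[Section 6]{PY09}). An element is determined by its vertical strip. Two vertical strips are disjoint or nested, and $P'\subsetneq P$ implies $n'>n$. If $P$ is the smallest strip strictly containing $P'$, then $P'$ is called a \emph{child} of $P$. In this case, $F'$ is the simple composition of $F$ and a transition map, or an allowed parabolic composition of $F$ and an element of $\cR$.

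\medskip

\noindent\textbf{(F4)} \emph{Lengths and widths} (the stretched exponential estimate of \cite{PY09}). There is a constant $\gamma>0$ such that every element satisfies
$$\max\{|P|,|Q|\}\leq C\exp(-C^{-1}n^{\gamma}).$$

\noindent\textbf{(F5)} \emph{Number of children} (\cite[Section 8]{PY09}). For $0<\epsilon<1$, a strip $P$ has at most $C\epsilon^{-C_0\eta}$ children $P'$ with $|P'|\geq\epsilon|P|$. Here $C_0$ is a fixed constant of the same kind as $C$.

\subsection{Stable curves, parabolic cores and critical strips}

A \emph{stable curve} is the intersection of an infinite strictly decreasing sequence of vertical strips. The union of the stable curves is denoted by $\widetilde\cR^\infty_+$. Unstable curves and their union $\widetilde\cR^\infty_-$ are defined from horizontal strips.

\medskip

\noindent\textbf{(F6)} \emph{The stable lamination} (\cite[Section 10]{PY09}). The set $\widetilde\cR^\infty_+$ is a lamination with Lipschitz holonomy, of transverse Hausdorff dimension $d_s=d_s^0+o(1)$. There is a Gibbs measure on the set of stable curves such that, for every $P$, the mass of the curves contained in $P$ lies between $C^{-1}|P|^{d_s}$ and $C|P|^{d_s}$.

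\medskip

The \emph{parabolic core} $c(P)$ consists of the points of $P\cap W^s(\Lambda,\widehat R)$ that lie in no child of $P$. The core $c(Q)$ is defined by time reversal. For each interval $I_m$, there is a notion of $I_m$-critical strip in \cite[Section 5]{PY09}. We call a strip \emph{critical} if it is $I_m$-critical for all large $m$. Only the following two properties of this notion matter here.

\medskip

\noindent\textbf{(F7)} \emph{Cores} (\cite[Section 11, in particular Proposition 62]{PY09}). If $c(P)\neq\emptyset$, then $Q$ is critical, $F(c(P))\subset Q\cap L_u$, and
$$\diam F(c(P))\leq C|Q|^{(1-\eta)/2}.$$

\noindent\textbf{(F8)} \emph{Critical strips} (\cite[Definition 2 and Subsection 11.5.9]{PY09}). If both strips of an element of $\cR(I_m)$ are $I_m$-critical, then their widths are less than $|I_m|^\beta$. Moreover, there is an exponent $\kappa=d_s^0+d_u^0-1+o(1)$ such that
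$$\sum_{Q\text{ critical}}|Q|^{\kappa}<\infty\quad\text{and}\quad\sum_{P\text{ critical}}|P|^{\kappa}<\infty.$$

Since $|I_m|\to0$, the two strips of an element cannot both be critical. Hence, by (F7),
\begin{equation}\label{e.onecore}
c(P)=\emptyset\quad\text{or}\quad c(Q)=\emptyset\qquad\text{for every }(P,Q,n)\in\cR.
\end{equation}

\subsection{The exceptional part of the stable set}

The exceptional set is
$$\cE^+:=\{z\in W^s(\Lambda,\widehat R)\cap R:\ g^n(z)\notin\widetilde\cR^\infty_+\text{ for all }n\geq0\}.$$
The set $W^s(\Lambda)$ is the union of the backward iterates of $\widetilde\cR^\infty_+$ and $\cE^+$. Therefore (see \cite[Section 2]{MP}),
\begin{equation}\label{e.reduction}
\HD(W^s(\Lambda))=\max\{1+d_s,\HD(\cE^+)\}.
\end{equation}

Given $F_0,\dots,F_k\in\cR$, let $\cE^+(P_0,\dots,P_k)$ be the set of $z_0\in\cE^+$ such that $z_j\in c(P_j)$ for $0\leq j\leq k$, where $z_{j+1}:=G(F_j(z_j))$. The sequence $(P_0,\dots,P_k)$ is \emph{admissible} if this set is not empty.

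\medskip

\noindent\textbf{(F9)} \emph{Admissible sequences} (\cite[Subsection 11.7, Lemma 24 and p.~193]{PY09}). For each $k\geq1$, the sets $\cE^+(P_0)$ cover $\cE^+$, and $\cE^+(P_0)$ is the union of the sets $\cE^+(P_0,\dots,P_k)$. An admissible sequence satisfies $\max\{|P_1|,|Q_1|\}\leq\varepsilon_0^\beta$ and
$$\max\{|P_{j+1}|,|Q_{j+1}|\}\leq C|Q_j|^{\beta(1-\eta)/(1+\tau)}\qquad(j\geq1).$$
The number of admissible sequences with given $P_0$ and $Q_k$ is at most $C|Q_k|^{-C_0\eta}$.

\medskip

Put $\widehat\beta:=(1+\beta)/2>1$. Since $\varepsilon_0$, $\eta$ and $\tau$ are small, (F9) gives
\begin{equation}\label{e.decay}
\max\{|P_{j+1}|,|Q_{j+1}|\}\leq|Q_j|^{\widehat\beta}\qquad(j\geq1).
\end{equation}
Consequently,
\begin{equation}\label{e.product}
|Q_k|\leq\varepsilon_0^{\widehat\beta^k}\quad\text{and}\quad\prod_{j=1}^{k-1}|Q_j|\geq|Q_k|^{1/(\widehat\beta-1)}.
\end{equation}

\subsection{Some notation for Hausdorff contents}

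For $\nu>0$, let $m^\nu_\infty(E)$ be the infimum of $\sum_i(\diam U_i)^\nu$ over all countable coverings $(U_i)$ of $E$. This quantity is countably subadditive and does not increase under $1$-Lipschitz maps. If $m^\nu_\infty(E)=0$, then $\HD(E)\leq\nu$.

We will use the exponent
$$d_*:=\frac{2\,(\kappa+(C_0+2)\eta)}{1-\eta}=2(d_s^0+d_u^0-1)+o(1).$$
By \eqref{e.gap}, (F6) and the inequality $d_s^0+d_u^0>1$, we can assume that
\begin{equation}\label{e.dstar}
C_0\eta<d_*<\min\{d_s,d_u\}\quad\text{and}\quad1+C_0\eta<d_s+d_u.
\end{equation}

\section{Affine-like iterates have controlled higher derivatives}\label{s.derivatives}

The purpose of this section is to prove the following estimate.

\begin{proposition}\label{p.Cr}
Let $r\geq2$. If $\varepsilon_0$ is small enough in terms of $r$ and $\eta$, then every element of $\cR$ of length $n\geq1$ satisfies $\|A\|_r+\|B\|_r\leq C_r$ and
$$\|A_x\|_{r-1}\leq C_r\,n^{r-1}|P|,\qquad\|B_y\|_{r-1}\leq C_r\,n^{r-1}|Q|.$$
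\end{proposition}

We start with formulas for compositions, in the spirit of \cite[Section 3]{PY09}. Let $F$ be a simple or allowed parabolic composition of elements $F_0$ and $F_1$ of positive lengths. Let $\Gamma=(\Gamma_1,\Gamma_2)$ be the identity in the first case and $G$ in the second. For $(y,x)\in\Sigma_F$ and $z=\phi_F(y,x)$, let $X(y,x)$ be the abscissa of $F_0(z)$ and let $Y(y,x)$ be the ordinate of $\Gamma(F_0(z))$. Then
\begin{equation}\label{e.comp}
A=A_0(y,X),\qquad B=B_1(Y,x),\qquad Y=\Gamma_2(X,B_0(y,X)).
\end{equation}
Moreover, $H(X,y,x)=0$, where
$$H(\xi,y,x):=\Gamma_1(\xi,B_0(y,\xi))-A_1\big(\Gamma_2(\xi,B_0(y,\xi)),x\big).$$
Put $\Delta:=H_\xi(X,y,x)$ and $J:=\det D\Gamma(X,B_0(y,X))$. Differentiating the equation for $X$ with respect to $x$ gives $\Delta X_x=A_{1,x}(Y,x)$, so $\Delta\neq0$. Together with \eqref{e.comp} and \eqref{e.jac}, this yields
\begin{equation}\label{e.AxBy}
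\begin{aligned}
A_x&=A_{0,x}(y,X)\,A_{1,x}(Y,x)\,\Delta^{-1},\\
B_y&=B_{0,y}(y,X)\,B_{1,y}(Y,x)\,J\,\Delta^{-1}.
\end{aligned}
\end{equation}
In the simple case,
\begin{equation}\label{e.simple}
X=A_1(Y,x),\quad Y=B_0(y,X),\quad\Delta=1-A_{1,y}(Y,x)B_{0,x}(y,X).
\end{equation}
In the parabolic case, \eqref{e.AxBy}, \eqref{e.width} and (F1) give
\begin{equation}\label{e.Delta}
|\Delta|\geq C^{-1}\delta^{1/2}.
\end{equation}

The next lemma concerns first derivatives only. It is all that Section \ref{s.B} needs from this section.

\begin{lemma}\label{l.charts}
\emph{(a)} One has $|X_x|+|X_y|\leq\theta_0$ and $|Y_x|+|Y_y|\leq\theta_0$.

\emph{(b)} Let $P'$ be a descendant of $P$ of generation $m\geq1$. Then $|P'|\leq\theta_0^m|P|$, and $\phi_{F'}(y,x)=\phi_F(y,Z(y,x))$ for a function $Z$ with
$$|Z_x|+|Z_y|\leq\theta_0,\qquad|Z_x|\leq C|P'|/|P|.$$

\emph{(c)} Let $Q'$ be a descendant of $Q$ of generation $m\geq1$. Then $|Q'|\leq\theta_0^m|Q|$, and $\psi_{F'}(y,x)=\psi_F(Z(y,x),x)$ for a function $Z$ with
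$$|Z_x|+|Z_y|\leq\theta_0,\qquad|Z_y|\leq C|Q'|/|Q|.$$
\end{lemma}

\begin{proof}
(a) Let $h$ be the larger of the suprema of $|X_x|+|X_y|$ and $|Y_x|+|Y_y|$. In the simple case, \eqref{e.simple} and \eqref{e.cone} give $h\leq\theta_0\max\{1,h\}$, so $h\leq\theta_0$. In the parabolic case, $|H_x|+|H_y|\leq C(|P_1|+|Q_0|)\leq C\delta$. Thus \eqref{e.Delta} and \eqref{e.comp} give $h\leq C\delta^{1/2}\leq C\varepsilon_0^{1/2}\leq\theta_0$.

(b) For $m=1$, (F3) allows us to take $Z=X$, or $Z=A'$ if $F$ has length $0$. In general, $Z$ is obtained by $m$ successive substitutions of such functions in the variable $x$. By the chain rule, $|Z_x|+|Z_y|\leq\theta_0$ and $|Z_x|\leq\theta_0^m$. The remaining bounds follow from $A'_x=A_x(y,Z)Z_x$ and (F1).

Part (c) is proved in the same way, using $Y$.
\end{proof}

An induction with ordinary $C^r$ norms would lose a constant factor at each composition. We avoid this with a truncated form of Cauchy's method of majorants. For a smooth function $f$ on a rectangle, $j\geq1$ and $0\leq\omega\leq1$, set
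$$[f]_{j,\omega}:=\sup_p\sum_{1\leq|\alpha|\leq j}\omega^{|\alpha|-1}\frac{|\partial^\alpha f(p)|}{\alpha!}.$$
This seminorm is continuous and non-decreasing in $\omega$. It equals $\sup(|f_x|+|f_y|)$ for $\omega=0$, and it takes the value $1$ on the coordinate functions.

\begin{lemma}\label{l.majorant}
If $[f_1]_{j,\omega}\leq1$ and $[f_2]_{j,\omega}\leq1$, then $[f(f_1,f_2)]_{j,\omega}\leq[f]_{j,\omega}$.
\end{lemma}

\begin{proof}
For $\omega=0$ this is the chain rule. For $\omega>0$, give a polynomial $\sum a_\alpha w^\alpha$ the norm $\sum|a_\alpha|\omega^{|\alpha|}$. This norm is submultiplicative and does not increase under truncation. Let $T_1,T_2$ be the Taylor polynomials of order $j$ of $f_1,f_2$ at a point $p$, without their constant terms. Their norms are at most $\omega$. The corresponding polynomial of $f(f_1,f_2)$ is a truncation of
$$\sum_{1\leq|\alpha|\leq j}\frac{\partial^\alpha f(f_1(p),f_2(p))}{\alpha!}\,T_1^{\alpha_1}T_2^{\alpha_2},$$
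so its norm is at most $\omega[f]_{j,\omega}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.Cr}]
Let $\theta:=(1+\theta_0)/2$. By \eqref{e.cone}, there is $\omega>0$, depending only on $r$ and the family, such that $[A]_{r,\omega},[B]_{r,\omega}\leq\theta$ for all transition maps. Write $[\,\cdot\,]_j$ for $[\,\cdot\,]_{j,\omega}$. We show by induction on $n$ that
\begin{equation}\label{e.ind1}
[A]_r\leq\theta,\qquad[B]_r\leq\theta,
\end{equation}
\begin{equation}\label{e.ind2}
[\log|A_x|]_{r-1}\leq(2n-1)D,\qquad[\log|B_y|]_{r-1}\leq(2n-1)D,
\end{equation}
for a constant $D\geq1$ depending only on $r$ and the family. In this proof, the constants $C_r$ do not depend on $D$. Taking exponentials, \eqref{e.ind2} implies
\begin{equation}\label{e.ind3}
\|A_x\|_{r-1}\leq C_r(Dn)^{r-1}|P|,\qquad\|B_y\|_{r-1}\leq C_r(Dn)^{r-1}|Q|,
\end{equation}
so the proposition will follow.

The case $n=1$ holds if $D$ is large. For $n>1$, use (F2) to write $F$ as a composition of shorter elements $F_0,F_1$. We claim that
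\begin{equation}\label{e.claim}
[X]_r\leq1,\qquad[Y]_r\leq1,\qquad[\log|\Delta|]_{r-1}+[\log|J|]_{r-1}\leq C_r.
\end{equation}
Assume this for the moment, and take $D$ larger than the last constant. Lemma \ref{l.majorant} and \eqref{e.comp} give \eqref{e.ind1}. Lemma \ref{l.majorant} and \eqref{e.AxBy} bound both seminorms in \eqref{e.ind2} by
$$(2n_0-1)D+(2n_1-1)D+D\leq(2n-1)D.$$
It remains to prove \eqref{e.claim}.

\smallskip

\emph{Simple composition.} For $0\leq\omega'\leq\omega$, let $h(\omega'):=\max\{[X]_{r,\omega'},[Y]_{r,\omega'}\}$. This function is continuous, and $h(0)\leq\theta_0$ by Lemma \ref{l.charts}(a). By \eqref{e.simple}, Lemma \ref{l.majorant} and the induction hypothesis, $h(\omega')\leq1$ implies $h(\omega')\leq\theta$. Hence $h$ takes no value in $(\theta,1]$, and so $h(\omega)\leq\theta$. Now \eqref{e.simple} shows that $\|\Delta\|_{r-1}\leq C_r$ and $\Delta\geq1-\theta_0^2$. Since $J=1$, we obtain \eqref{e.claim}.

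\smallskip

\emph{Parabolic composition.} By \eqref{e.delta}, $|P_1|\leq C\varepsilon_0$ and $|P_1|\leq C\delta|P_1|^\eta$. By (F4), $n_1$ is bounded by a fixed power of $\log(1/|P_1|)$. The same statements hold for $Q_0$ and $n_0$. If $\varepsilon_0$ is small in terms of $r$, $\eta$ and $D$, the estimates \eqref{e.ind3} for $F_0$ and $F_1$ therefore give
$$\|A_{1,x}\|_{r-1}\leq\delta,\qquad\|B_{0,y}\|_{r-1}\leq\delta.$$
By \eqref{e.ind1}, the derivatives of $H$ of orders $1$ to $r$ are bounded by $C_r$. Since $H_x=-A_{1,x}$ and $H_y$ contains the factor $B_{0,y}$, those derivatives that involve $x$ or $y$ are bounded by $C_r\delta$.

We deduce, by induction on $|\alpha|$, that
\begin{equation}\label{e.Xsmall}
|\partial^\alpha X|\leq C_r\delta^{1/2}\qquad(1\leq|\alpha|\leq r).
\end{equation}
Indeed, applying $\partial^\alpha$ to $H(X,y,x)=0$ expresses $\Delta\,\partial^\alpha X$ as a sum of at most $C_r$ terms. Each term is a derivative of $H$ times a product of derivatives of $X$ of orders less than $|\alpha|$. Either the derivative of $H$ involves $x$ or $y$, or it is $\partial_\xi^jH$ with $j\geq2$ and the product has $j$ factors. In both cases the term is bounded by $C_r\delta$. Thus \eqref{e.Xsmall} follows from \eqref{e.Delta}.

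By \eqref{e.comp}, the function $Y$ also satisfies \eqref{e.Xsmall}. As $\delta\leq C\varepsilon_0$, we get $[X]_r,[Y]_r\leq1$. Next, the derivatives of $\Delta=H_\xi(X,y,x)$ of orders $1$ to $r-1$ are bounded by $C_r\delta^{1/2}$. So \eqref{e.Delta} gives $[\log|\Delta|]_{r-1}\leq C_r$. Finally, $[\log|J|]_{r-1}\leq C_r$, because $G$ is a restriction of the diffeomorphism $g^{N_0}$. This proves \eqref{e.claim} and the proposition.
\end{proof}

\section{The stable set $W^s(\Lambda)$ has Hausdorff dimension $1+d_s$}\label{s.A}

In view of \eqref{e.reduction}, \eqref{e.dstar} and time reversal, Theorem \ref{t.A} is a consequence of the following bound.

\begin{theorem}\label{t.E}
$\HD(\cE^+)\leq1+d_*=1+2(d_s^0+d_u^0-1)+o(1)$.
\end{theorem}

Fix an integer $r\geq2$ such that
\begin{equation}\label{e.r}
\frac{2}{r(\widehat\beta-1)}\leq\eta.
\end{equation}
Since $r$ does not depend on $\varepsilon_0$, we may use Proposition \ref{p.Cr} at order $r+1$.

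An \emph{$r$-arc} is a $C^r$ map $\sigma:[0,1]\to\mathbb{R}^2$ whose derivatives of orders $1$ to $r$ are bounded by $1$. For $E\subset\mathbb{R}^2$, let $\cN(E)$ be the least number of $r$-arcs whose images cover $E$.

Part (b) of the next lemma is an elementary case of Yomdin's argument \cite{Yo}. We include the proof.

\begin{lemma}\label{l.yomdin}
\emph{(a)} Let $\Psi$ be a map from a rectangle $\Pi$ to $\mathbb{R}^2$ with $\|\Psi\|_r\leq T$, where $T\geq1$. Then $\cN(\Psi(E\cap\Pi))\leq C_{r,\Pi}\,T\,\cN(E)$.

\emph{(b)} Let $S_h(x,y):=(x,y/h)$, where $0<h\leq1$. Then
$$\cN\big(S_h(E)\cap(\mathbb{R}\times[0,1])\big)\leq C_r\,h^{-1/r}\cN(E).$$
\end{lemma}

\begin{proof}
It suffices to treat the image of one $r$-arc $\sigma=(\sigma_1,\sigma_2)$. Whenever we pass to a subinterval, we reparametrize it affinely by $[0,1]$. In this way, a curve whose derivatives of orders $1$ to $r$ are bounded by $T'\geq1$ splits into $\lceil T'\rceil$ $r$-arcs.

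(a) Extend $\Psi$ to the plane with $C^r$ norm at most $C_{r,\Pi}T$. The derivatives of $\Psi\circ\sigma$ are then bounded by $C_{r,\Pi}T$, and we subdivide.

(b) Cut $[0,1]$ into $\lceil h^{-1/r}\rceil$ equal pieces. On each reparametrized piece, $f:=\sigma_2/h$ satisfies $|f^{(r)}|\leq1$. If $p$ is its Taylor polynomial of order $r-1$ at $0$, then $f-p$ and its first $r$ derivatives are bounded by $1$. So $\{0\leq f\leq1\}$ is contained in $\{|p|\leq2\}$, which is a union of at most $2r$ intervals.

Reparametrize one of these intervals. Then $p$ becomes a polynomial of degree less than $r$ bounded by $2$ on $[0,1]$, and hence its derivatives are bounded by $C_r$. The derivatives of $f-p$ and of $\sigma_1$ are still bounded by $1$. A last subdivision into $C_r$ pieces completes the proof.
\end{proof}

Although $F^{-1}$ expands by a factor of order $1/|Q|$, it increases $\cN$ only by a small power of this factor:

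\begin{lemma}\label{l.pullback}
For every $F=(P,Q,n)\in\cR$ and every set $E$,
$$\cN(F^{-1}(E\cap Q))\leq C_r\,|Q|^{-2/r}\cN(E).$$
\end{lemma}

\begin{proof}
We may assume that $n\geq1$. Write $\Sigma_F=[y^-,y^+]\times I^s$, and set
$$b(x):=\frac{B(y^+,x)-B(y^-,x)}{|Q|},\qquad v(y,x):=\frac{B(y,x)-B(y^-,x)}{|Q|\,b(x)}.$$
The numerators are integrals of $B_y$. By (F1), we have $C^{-1}\leq|b|\leq C$ and $v_y\geq C^{-1}$. By Proposition \ref{p.Cr}, the $C^r$ norms of $b$ and $v$ are at most $C_rn^{C_r}$. Hence $\chi(y,x):=(x,v(y,x))$ is a diffeomorphism from $\Sigma_F$ onto $I^s\times[0,1]$, and $\|\chi^{-1}\|_r\leq C_rn^{C_r}$.

On the rectangle containing $Q$, define
$$\Theta(x,y):=\left(x,\frac{y-B(y^-,x)}{b(x)}\right).$$
Then $S_{|Q|}\circ\Theta\circ\psi_F=\chi$. So $S_{|Q|}\circ\Theta$ maps $Q$ onto $I^s\times[0,1]$, and
$$F^{-1}=(\phi_F\circ\chi^{-1})\circ S_{|Q|}\circ\Theta\quad\text{on }Q.$$
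The two outer maps have $C^r$ norms at most $C_rn^{C_r}$, and their domains belong to a fixed finite list of rectangles. By Lemma \ref{l.yomdin},
$$\cN(F^{-1}(E\cap Q))\leq C_r\,n^{C_r}|Q|^{-1/r}\cN(E).$$
By (F4), the factor $n^{C_r}$ is at most a constant, depending on $r$, times $|Q|^{-1/r}$.
\end{proof}

We can now cover the pieces of the exceptional set.

\begin{lemma}\label{l.cover}
Fix $P_0$. There is a constant $D$, depending only on $g$, $r$ and $P_0$, with the following property. If $(P_0,\dots,P_k)$ is admissible, $k\geq1$ and $\rho:=|Q_k|^{(1-\eta)/2}$, then $\cE^+(P_0,\dots,P_k)$ is covered by at most
$$D^k\,|Q_k|^{-\eta}\rho^{-1}$$
squares of side $\rho$.
\end{lemma}

\begin{proof}
The value of $D$ may increase from line to line. By (F7), the abscissas of the points of $F_k(c(P_k))$ lie in a closed interval $W$ of length at most $C\rho$. Define compact sets $\cV_j\subset P_j$ by
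$$\cV_k:=\phi_{F_k}\big(\{(y,x)\in\Sigma_{F_k}:x\in W\}\big)$$
and
$$\cV_j:=F_j^{-1}\big(Q_j\cap G^{-1}(\cV_{j+1}\cap L_s)\big)\qquad(0\leq j<k).$$
Then $c(P_k)\subset\cV_k$, and hence $\cE^+(P_0,\dots,P_k)\subset\cV_0$.

We first bound the area of $\cV_0$. We have $\Leb_2(\cV_k)\leq C|P_k|\rho$. By \eqref{e.jac} and (F1), the Jacobian of $F_j^{-1}\circ G^{-1}$ is at most $C|P_j|/|Q_j|$. Since $|P_{j+1}|\leq|Q_j|$ for $j\geq1$ by \eqref{e.decay}, we get
\begin{equation}\label{e.area}
\Leb_2(\cV_0)\leq C^{k+1}\rho\,|P_0|\prod_{j=0}^{k-1}\frac{|P_{j+1}|}{|Q_j|}\leq D^k\rho.
\end{equation}

Next, we consider the boundary of $\cV_0$. The maps $F_j$ and $G$ are restrictions of diffeomorphisms of $M$, so
$$\partial\cV_j\subset\partial P_j\cup F_j^{-1}\Big(Q_j\cap G^{-1}\big(\partial L_s\cup(\partial\cV_{j+1}\cap L_s)\big)\Big).$$
By Proposition \ref{p.Cr}, $\cN(\partial P_j)$ and $\cN(\partial\cV_k)$ are at most $C_r$. The number $\cN(\partial L_s)$ is finite, and $G^{-1}$ extends from $L_s$ to a smooth map on a rectangle. Thus Lemmas \ref{l.yomdin}(a) and \ref{l.pullback} give
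$$1+\cN(\partial\cV_j)\leq D\,|Q_j|^{-2/r}\big(1+\cN(\partial\cV_{j+1})\big).$$
By \eqref{e.product} and \eqref{e.r}, it follows that
\begin{equation}\label{e.boundary}
\cN(\partial\cV_0)\leq D^k\prod_{j=1}^{k-1}|Q_j|^{-2/r}\leq D^k|Q_k|^{-\eta}.
\end{equation}

Finally, take a grid of closed squares of side $\rho$. A square that meets $\cV_0$ either lies inside $\cV_0$ or meets $\partial\cV_0$. By \eqref{e.area}, there are at most $D^k/\rho$ squares of the first kind. An $r$-arc meets at most $C/\rho$ squares, so by \eqref{e.boundary} there are at most $CD^k|Q_k|^{-\eta}/\rho$ squares of the second kind.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.E}]
Since $\cR$ is countable, it is enough to treat one set $\cE^+(P_0)$. By Lemma \ref{l.cover} and the definition of $d_*$,
\begin{align*}
m^{1+d_*}_\infty(\cE^+(P_0,\dots,P_k))&\leq D^k|Q_k|^{-\eta+d_*(1-\eta)/2}\\
&=D^k|Q_k|^{\kappa+(C_0+1)\eta}.
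\end{align*}
We sum over the admissible sequences $(P_0,\dots,P_k)$. By (F7), the strip $Q_k$ is critical. By (F9), each $Q_k$ occurs at most $C|Q_k|^{-C_0\eta}$ times. Using also \eqref{e.product}, we obtain
$$m^{1+d_*}_\infty(\cE^+(P_0))\leq C\,D^k\,\varepsilon_0^{\eta\widehat\beta^k}\sum_{Q\text{ critical}}|Q|^\kappa.$$
The series converges by (F8), and the factor in front of it tends to $0$ as $k\to\infty$. Hence $m^{1+d_*}_\infty(\cE^+(P_0))=0$. This establishes Theorem \ref{t.E}, and with it Theorem \ref{t.A}.
\end{proof}

\begin{remark}
Yomdin's theorem applied directly to $g$ would give an error factor $e^{\epsilon n}$ after $n$ iterates. The stretched exponential bound (F4) is too weak to absorb such a factor. This is why we treat each affine-like iterate as a single step, which requires Proposition \ref{p.Cr}.
\end{remark}

\section{The horseshoe $\Lambda$ has Hausdorff dimension $d_s+d_u$}\label{s.B}

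The set $\Lambda$ is covered by finitely many iterates of $\Lambda\cap R$. For the upper bound in Theorem \ref{t.B}, we split $\Lambda\cap R$ into three parts.

A \emph{marked element} is a pair $(F,i)$, with $F=(P,Q,n)\in\cR$ and $0\leq i\leq n$, such that $g^i(P)$ lies in one rectangle $R_a$ and the map
$$\Phi_{F,i}:=g^i\circ\phi_F=g^{i-n}\circ\psi_F:\Sigma_F\to R_a$$
is $1$-Lipschitz for the maximum norms. The elements of length $0$ are marked, with $i=0$. The changes of variables in Lemma \ref{l.charts}(b) and (c) are $1$-Lipschitz. Therefore, if $(F,i)$ is marked, then
\begin{equation}\label{e.marked}
\begin{aligned}
&(F',i)\text{ is marked whenever }P'\subset P,\\
&(F',i+n'-n)\text{ is marked whenever }Q'\subset Q.
\end{aligned}
\end{equation}

For $z\in\Lambda\cap R$, let $\cM(z)$ be the set of marked elements $(F,i)$ with $z\in g^i(P)$. Such a pair is \emph{blocked in the future} if $g^{-i}(z)\in c(P)$, and \emph{blocked in the past} if $g^{n-i}(z)\in c(Q)$. Let $\Lambda^+$, resp. $\Lambda^-$, be the set of $z\in\Lambda\cap R$ for which infinitely many members of $\cM(z)$ are blocked in the future, resp. in the past. Finally, for $F\in\cR$, let
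$$\Omega_F:=\{p\in\Sigma_F:\ \phi_F(p)\in\widetilde\cR^\infty_+\text{ and }\psi_F(p)\in\widetilde\cR^\infty_-\}.$$

\begin{lemma}\label{l.decomposition}
One has
$$\Lambda\cap R\subset\Lambda^+\cup\Lambda^-\cup\bigcup_{(F,i)\text{ marked}}\Phi_{F,i}(\Omega_F).$$
\end{lemma}

\begin{proof}
Let $z\in\Lambda\cap R$. The set $\cM(z)$ contains an element of length $0$. If $(F,i)\in\cM(z)$ is not blocked in the future, then $g^{-i}(z)$ lies in a child of $P$, and \eqref{e.marked} gives a longer member of $\cM(z)$. The same holds, with a child of $Q$, if $(F,i)$ is not blocked in the past. By \eqref{e.onecore}, one of these two cases always occurs. So the lengths of the members of $\cM(z)$ are unbounded.

If $z\notin\Lambda^+\cup\Lambda^-$, choose $(F,i)\in\cM(z)$ longer than all the blocked members. Starting from $P$, we can then pass indefinitely to children containing $g^{-i}(z)$. Starting from $Q$, we can pass indefinitely to children containing $g^{n-i}(z)$. This means that $z\in\Phi_{F,i}(\Omega_F)$.
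\end{proof}

To estimate the three parts, we need to count strips. For $0<\rho\leq1$, let $\cS(P,\rho)$ be the set of maximal strips $P'\subset P$ with $|P'|\leq\rho|P|$, and define $\cS(Q,\rho)$ likewise. Some of these strips may be far thinner than $\rho|P|$. Part (b) below controls their contribution.

\begin{lemma}\label{l.sums}
Let $d>d_s$ and $e>C_0\eta$. There is a constant $D$ such that, for all $P$ and all $0<\rho\leq1$:
\begin{itemize}
\item[(a)] at most $D\rho^{-d}$ strips $P'\subset P$ satisfy $|P'|>\rho|P|$;
\item[(b)] $\displaystyle\sum_{P'\in\cS(P,\rho)}(|P'|/|P|)^{e}\leq D\rho^{e-d}$.
\end{itemize}
The same holds for horizontal strips, with $d>d_u$.
\end{lemma}

\begin{proof}
The descendants of $P$ of generation $m$ are disjoint. By (F6), they satisfy $\sum|P'|^{d_s}\leq C|P|^{d_s}$. By Lemma \ref{l.charts}, their widths are at most $\theta_0^m|P|$. Summing over $m$, we get
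\begin{equation}\label{e.sum}
\sum_{P'\subset P}(|P'|/|P|)^d\leq C\sum_{m\geq0}\theta_0^{m(d-d_s)}<\infty,
\end{equation}
uniformly in $P$. This implies (a).

For (b), we may assume that $\rho<1$. Each member of $\cS(P,\rho)$ is a child of a strip $\widetilde P\subset P$ with $w:=|\widetilde P|/|P|>\rho$. Fix $\widetilde P$ and put $\epsilon:=\rho/w<1$. The children in question satisfy $|P'|\leq\epsilon|\widetilde P|$. Grouping them dyadically and using (F5), we see that they contribute at most
$$Cw^e\sum_{j\geq0}(2^{-j}\epsilon)^{e-C_0\eta}\leq D\,w^e\epsilon^{e-C_0\eta}\leq D\,w^e\epsilon^{e-d}=D\,\rho^{e-d}w^d.$$
It remains to sum over $\widetilde P$ using \eqref{e.sum}.
\end{proof}

In the rest of this section, $D$ denotes constants that may depend on $g$, $\eta$ and the chosen exponents, but not on the elements of $\cR$ or on $\rho$.

\begin{lemma}\label{l.product}
For every $F\in\cR$, one has $\HD(\Omega_F)\leq d_s+d_u$.
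\end{lemma}

\begin{proof}
Take $d>d_s$, $d'>d_u$ and $\nu>d+d'$. By \eqref{e.dstar}, $\nu-1>C_0\eta$. For $0<\rho<1$, the set $\Omega_F$ is covered by the sets
$$\phi_F^{-1}(P')\cap\psi_F^{-1}(Q''),\qquad P'\in\cS(P,\rho),\quad Q''\in\cS(Q,\rho).$$
Put $a:=|P'|/|P|$ and $b:=|Q''|/|Q|$. By Lemma \ref{l.charts}, the points $(y,x)$ of such a set satisfy
$$|x-f_1(y)|\leq Ca,\qquad|y-f_2(x)|\leq Cb,$$
for two $\theta_0$-Lipschitz functions $f_1,f_2$. Since $\theta_0<1$, the set has diameter at most $C\max\{a,b\}$. It also lies within distance $C\min\{a,b\}$ of a Lipschitz graph. So it is covered by $C\max\{a,b\}/\min\{a,b\}$ squares of side $\min\{a,b\}$, and its $\nu$-content is at most $C(ab^{\nu-1}+a^{\nu-1}b)$.

Lemma \ref{l.sums}(b), with $e=1$ and $e=\nu-1$, now gives $m^\nu_\infty(\Omega_F)\leq D\rho^{\nu-d-d'}$. Letting $\rho\to0$, we find $m^\nu_\infty(\Omega_F)=0$.
\end{proof}

We turn to the blocked points. For $F\in\cR$ with $c(P)\neq\emptyset$, set
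$$E_F:=\phi_F^{-1}(c(P)\cap\Lambda)\subset\Sigma_F.$$
This set is thin in the $x$ direction by (F7). In the $y$ direction, we subdivide it according to the past of its points.

\begin{lemma}\label{l.core}
Let $d>d_u$ and $\nu>1+C_0\eta$. If $c(P)\neq\emptyset$, then
$$m^\nu_\infty(E_F)\leq D\,|Q|^{(\nu-d)(1-\eta)/2}+D\sum_{\substack{F'\in\cR:\ Q'\subset Q\\ P'\text{ critical}}}|P'|^{\nu(1-\eta)/2}.$$
\end{lemma}

\begin{proof}
Put $\rho:=|Q|^{(1-\eta)/2}$. By (F7), the $x$-coordinates of the points of $E_F$ lie in an interval $W$ of length at most $C\rho$.

Let $p\in E_F$, so that $\psi_F(p)\in Q\cap\Lambda$. Starting from $Q$, follow the successive children containing $\psi_F(p)$. There are two possibilities:
\begin{itemize}
\item[(i)] we reach a strip $Q'\in\cS(Q,\rho)$;
\item[(ii)] we stop at a strip $Q'\subset Q$ with $|Q'|>\rho|Q|$ and $\psi_F(p)\in c(Q')$.
\end{itemize}

Fix $Q'$ as in (i), and put $b:=|Q'|/|Q|\leq\rho$. By Lemma \ref{l.charts}(c), the corresponding points $p$ lie within distance $Cb$ of a $\theta_0$-Lipschitz graph over $W$. They are thus covered by $C\rho/b$ squares of side $b$. By Lemma \ref{l.sums}(b) with $e=\nu-1$, the total $\nu$-content of the points of type (i) is at most
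$$C\rho\sum_{Q'\in\cS(Q,\rho)}(|Q'|/|Q|)^{\nu-1}\leq D\rho^{\nu-d}.$$

Now fix $Q'$ as in (ii). By the time-reversed form of (F7), the strip $P'$ is critical, and the ordinates of the points of $(F')^{-1}(c(Q'))$ lie in an interval $W'$ of length at most $C|P'|^{(1-\eta)/2}$. So the corresponding points $p$ satisfy $\psi_F(p)=\psi_{F'}(y',x)$ with $(y',x)\in W'\times W$. By Lemma \ref{l.charts}(c), the map $\psi_F^{-1}\circ\psi_{F'}$ is $1$-Lipschitz. Hence these points form a set of diameter at most $C\max\{\rho,|P'|^{(1-\eta)/2}\}$, whose $\nu$-content is at most
$$D\rho^\nu+D|P'|^{\nu(1-\eta)/2}.$$
By Lemma \ref{l.sums}(a), at most $D\rho^{-d}$ strips $Q'$ occur in (ii). Summing over them proves the lemma.
\end{proof}

\begin{proposition}\label{p.blocked}
One has
\begin{align*}
\HD(\Lambda^+)&\leq\max\{1+C_0\eta,\ d_u+d_*\}<d_s+d_u,\\
\HD(\Lambda^-)&\leq\max\{1+C_0\eta,\ d_s+d_*\}<d_s+d_u.
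\end{align*}
\end{proposition}

\begin{proof}
The strict inequalities follow from \eqref{e.dstar}. By time reversal, it suffices to treat $\Lambda^+$. Let $\nu>\max\{1+C_0\eta,d_u+d_*\}$ and put $d:=\nu-d_*>d_u$. With this choice, both exponents in Lemma \ref{l.core} are at least $d_*(1-\eta)/2\geq\kappa+\eta$.

Every point of $\Lambda^+$ belongs to $\Phi_{F,i}(E_F)$ for infinitely many marked elements $(F,i)$ with $c(P)\neq\emptyset$. We sum the contents of these sets. Each $\Phi_{F,i}$ is $1$-Lipschitz, each $F$ carries at most $n+1$ marks, and $Q$ is critical by (F7). Moreover, a given strip $Q'$ is contained in at most $n'+1$ strips $Q$, all with $n\leq n'$. Lemma \ref{l.core} therefore gives
\begin{align*}
\sum_{(F,i)}m^\nu_\infty(\Phi_{F,i}(E_F))\leq{}&D\sum_{Q\text{ critical}}(n+1)|Q|^{\kappa+\eta}\\
&+D\sum_{P'\text{ critical}}(n'+1)^2|P'|^{\kappa+\eta}.
\end{align*}
By (F4), the quantities $(n+1)|Q|^\eta$ and $(n'+1)^2|P'|^\eta$ are bounded. So both series converge, by (F8). Since $m^\nu_\infty(\Lambda^+)$ is at most every tail of the series on the left, it is zero.
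\end{proof}

\begin{proof}[Proof of Theorem \ref{t.B}]
There are countably many marked elements, and the maps $\Phi_{F,i}$ are Lipschitz. Hence Lemmas \ref{l.decomposition} and \ref{l.product} and Proposition \ref{p.blocked} give $\HD(\Lambda)\leq d_s+d_u$.

The lower bound is standard. Fix a rectangle $R_a$. Let $K^+$ be the intersection of $\widetilde\cR^\infty_+$ with a horizontal segment crossing $R_a$, and let $K^-$ be the intersection of $\widetilde\cR^\infty_-$ with a vertical one. By (F2), transition maps pull stable curves back to stable curves and push unstable curves forward to unstable curves. Since the initial horseshoe is transitive, the transverse dimensions are the same in all rectangles. Thus $\HD(K^+)=d_s$ and $\HD(K^-)=d_u$.

By \eqref{e.cone}, each stable curve in $R_a$ meets each unstable curve in $R_a$ at exactly one point. The orbit of this point stays in $\widehat R$, so it belongs to $\Lambda$. Sliding along the leaves therefore defines a map from the subset $\widetilde\cR^\infty_+\cap\widetilde\cR^\infty_-\cap R_a$ of $\Lambda$ onto $K^+\times K^-$, and this map is Lipschitz by (F6). The Hausdorff dimension of a product of Borel sets is at least the sum of their dimensions \cite[Theorem 8.10]{Ma}. We conclude that
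$$\HD(\Lambda)\geq\HD(K^+\times K^-)\geq d_s+d_u,$$
which completes the proof.
\end{proof}

\end{document}
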